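\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Peq}{\mathbb{P}^N_{\sf eq}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Jrev}{\mathcal{J}^{\sf rev}}
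\newcommand{\TCRE}{\mathcal{TCRE}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\,\rm d}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[The Boltzmann--Grad limit of weakly perturbed hard spheres]{A variational approach to the Boltzmann--Grad limit of weakly perturbed hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider elastic hard spheres in the Boltzmann--Grad scaling whose velocities are perturbed by a vanishing noise. The noise can be arbitrarily weak, provided that the displacement it causes in unit time is large compared with the diameter of a sphere. For all initial data of finite energy and entropy, and on arbitrary time intervals, we show that every limit of the empirical measure is a DiPerna--Lions solution of the Boltzmann equation. The equation and its entropy inequality are obtained from two variational inequalities for the density and the collision rate. These also give a large deviation upper bound that is global in time.
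\end{abstract}
\maketitle

\section{Introduction}

By the theorem of DiPerna and Lions \cite{DL89,DL91}, the Boltzmann equation has a global solution for every initial datum of finite mass, energy and entropy. Its derivation from a gas of $N$ hard spheres of diameter $\eps$, in the Boltzmann--Grad scaling $N\eps^{d-1}=1$, is known for a much smaller class of solutions. Lanford's theorem \cite{Lan75,GST13} covers regular data for a fraction of the mean free time. It has been extended to all times near vacuum \cite{IP89}, and to singular data locally in time \cite{Qi26}. Deng, Hani and Ma \cite{DHM24,DHM25} proved convergence for as long as the equation has a regular solution with Gaussian bounds; see \cite{BGSS26} for a survey. For large data, such a solution is not known to exist beyond a short time. It is a long-standing question whether the global solutions of DiPerna and Lions describe a gas in the Boltzmann--Grad limit.

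The closest result we know is due to Rezakhanlou \cite{Rez04}. He obtained DiPerna--Lions solutions from a stochastic model in which particles within distance $\eps$ collide with probability of order $\eps^{\alpha}$, where $N\eps^{d-1+\alpha}$ is of order one and $\alpha\geq d+1$. In that regime, every particle passes through a diverging number of others between two collisions.

In this paper we answer the question for impenetrable spheres with exact elastic collisions, in the Boltzmann--Grad scaling itself, when the velocities are subject to a noise that disappears in the limit. The idea of adding a weak noise to a Hamiltonian system is that of Olla, Varadhan and Yau \cite{OVY93}, who used it to derive smooth solutions of the Euler equations. We do not treat the system without noise.

Our starting point is the approach of Erbar and He \cite{EH24} to the \emph{fuzzy} Boltzmann equation, in which collisions are delocalised by a spatial kernel. They treat the collision rate as an independent unknown and single out solutions by a functional made of entropy and dissipation terms. We show that a very weak noise is enough to delocalise the collisions of hard spheres, and that the variational structure survives when noise and diameter vanish together.

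We first describe the equation and the particle system and state the convergence theorem. After that we present the variational structure from which it follows.

\subsection{The Boltzmann equation}

Let $d\geq2$, $\T^d=\R^d/\Z^d$ and $\X=\T^d\times\R^d$, with points $z=(x,v)$. The Boltzmann equation for hard spheres reads
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=\int_{\R^d\times S^{d-1}}\big(f'f'_*-ff_*\big)B\dd v_*\dd\omega\;,\qquad B=\big((v-v_*)\cdot\omega\big)_+\;.
\end{equation}
Here $f_*,f',f'_*$ are the values of $f_t(x,\cdot)$ at $v_*$ and at
\[
v'=v-\big((v-v_*)\cdot\omega\big)\omega\;,\qquad v'_*=v_*+\big((v-v_*)\cdot\omega\big)\omega\;.
\]
We write $\cE(f)=\frac12\int|v|^2f$ for the energy, $\cH(f)=\int f\log f$ for the entropy, and
\[
\cD(f)=\frac14\int\big(f'f'_*-ff_*\big)\log\frac{f'f'_*}{ff_*}\,B\dd x\dd v\dd v_*\dd\omega
\]
for its dissipation. Let $\m$ be the product of Lebesgue measure on $\T^d$ and the standard Gaussian measure on $\R^d$. The relative entropy of $f$ is then $\cH(f|\m)=\cH(f)+\cE(f)+\frac d2\log2\pi$.

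Following \cite{EH24}, we separate the balance law from the law that determines the collision rate. Let $\Omega=[0,T]\times\T^d\times\R^{2d}\times S^{d-1}$ and $\dd\sigma=\dd t\dd x\dd v\dd v_*\dd\omega$. For $U:\Omega\to[0,\infty)$ set
\[
U^-=\int U(t,x,v,v_*,\omega)\dd v_*\dd\omega\;,\qquad U^+=\int U(t,x,v',v'_*,\omega)\dd v_*\dd\omega\;.
\]
These functions need not be locally integrable, so the balance law is formulated along characteristics. We write $g^\#_t(x,v)=g_t(x+tv,v)$.

\begin{definition}\label{def:TCRE}
Let $f\in C([0,T];L^1(\X))$ be a curve of probability densities with bounded energy. Let $U\geq0$ be invariant under $(v,v_*,\omega)\mapsto(v_*,v,-\omega)$. The pair $(f,U)$ solves the \emph{transport collision rate equation}, written $(f,U)\in\TCRE_T$, if $(U^\pm)^\#(\cdot,z)\in L^1(0,T)$ for a.e.\ $z$ and
\begin{equation}\label{eq:TCRE}
f_t^\#=f_0+\int_0^t(U^+-U^-)^\#_s\dd s\quad\text{a.e., for every }t\in[0,T]\;.
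\end{equation}
We call $f$ a \emph{DiPerna--Lions solution} of \eqref{BE} if $(f,ff_*B)\in\TCRE_T$.
\end{definition}

Such a solution is renormalised in the sense of \cite{DL89}. Indeed, $U^-/(1+f)\leq\int f_*B\dd v_*\dd\omega$ is locally integrable. The chain rule for $\log(1+f^\#)$ along a.e.\ characteristic then gives the local integrability of $U^+/(1+f)$ and the renormalised equation.

\subsection{Weakly perturbed hard spheres}

We consider $N$ spheres of diameter $\eps=N^{-1/(d-1)}$ with states $Z_i=(X_i,V_i)\in\X$. They move freely and collide elastically. At the times $h,2h,\dots$ every velocity receives a \emph{kick}
\[
V_i\longmapsto e^{-\gamma h}V_i+\theta\,\xi_{i,k}\;,\qquad\theta^2=1-e^{-2\gamma h}\;,
\]
where the $\xi_{i,k}$ are independent standard Gaussian vectors. This is a Langevin thermostat of strength $\gamma$, sampled at mesh $h$. Throughout we assume that $h=h_N$ and $\gamma=\gamma_N$ satisfy
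\begin{equation}\label{ass:noise}
h\to0\;,\qquad\gamma\to0\;,\qquad\sqrt\gamma/\eps\to\infty\;.
\end{equation}
For instance, $\gamma=\eps^2\log\log N$ is allowed.

Let $G_N$ be $\m^{\otimes N}$ conditioned on the spheres being disjoint. We denote by $\Peq$ the law on $[0,T]$ of the process started from $G_N$. For convenience $T$ is not a kick time for any $N$, which excludes only countably many values. We regard the empirical measure $\mu^N_t=\frac1N\sum_i\delta_{Z_i(t)}$ as an element of the Skorokhod space $D([0,T];\mathcal P(\X))$, where $\mathcal P(\X)$ carries the weak topology.

\begin{theorem}\label{thm:main}
Let $T>0$ and let $f_0$ be a probability density with finite energy and entropy. Let the initial laws $F^N$ be such that $\mu_0^N\to f_0$ in probability and $\sup_N\frac1N\cH(F^N|G_N)<\infty$.
\begin{enumerate}
\item The laws of $\mu^N$ are tight. Every limit point is concentrated on DiPerna--Lions solutions of \eqref{BE} with datum $f_0$ that conserve momentum.
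\item If $\frac1N\cH(F^N|G_N)\to\cH(f_0|\m)$, these solutions satisfy
\begin{equation}\label{eq:ineqs}
\cE(f_t)\leq\cE(f_0)\;,\qquad\cH(f_t)+\int_0^t\cD(f_s)\dd s\leq\cH(f_0)\qquad\forall t\in[0,T]\;.
\end{equation}
\item If in addition \eqref{BE} has a solution $\bar f\leq Ce^{-|v|^2/C}$ on $[0,T]$ with datum $f_0$, then $\mu^N\to\bar f$ in probability, uniformly in time.
\end{enumerate}
\end{theorem}

Every $f_0$ of finite energy and entropy admits initial laws as in (2), see Remark~\ref{rem:data}. Part (1) allows initial correlations that carry entropy of order $N$. In this form it is false without noise, as one sees by running Lanford's evolution for a short time and then reversing all velocities. We do not claim that the limit is unique in general. Non-uniqueness of renormalised solutions has been announced in \cite{OAI26}.

\subsection{Variational structure of the Boltzmann--Grad limit}

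For $u,r\geq0$ let
\[
\Phi(u|r)=\sup_{p\in\R}\big\{pu-(e^p-1)r\big\}=u\log\frac ur-u+r\;.
\]
We define the cost of a pair $(f,U)$ and the cost of its time reversal by
\[
\cJ(f,U)=\frac12\int_\Omega\Phi(U|ff_*B)\dd\sigma\;,\qquad\Jrev(f,U)=\frac12\int_\Omega\Phi(U|f'f'_*B)\dd\sigma\;.
\]
We have $\cJ(f,U)=0$ exactly when $U=ff_*B$. In that case $\Jrev(f,U)=\int_0^T\cD(f_t)\dd t$, by the change of variables $(v,v_*,\omega)\mapsto(v',v'_*,-\omega)$. Moreover,
\[
\cJ+\Jrev=\int_\Omega\Phi\big(U\big|\sqrt{ff_*f'f'_*}\,B\big)\dd\sigma+\frac12\int_\Omega\big(\sqrt{ff_*}-\sqrt{f'f'_*}\big)^2B\dd\sigma\;.
\]
Thus $\cH(f_T)-\cH(f_0)+\cJ+\Jrev$ is the functional of \cite{EH24} for the $\cosh$ structure, written for local collisions and one-way collision rates.

In the spatially homogeneous case, such functionals have been used to pass to the limit in Kac's model by Erbar \cite{Erb23} and, in the present one-way form, by Basile, Benedetto and Orrieri \cite{BBO26}. The limit from the fuzzy to the classical equation is carried out at the level of the equations in \cite{EH25}. For the particle system we prove the following.

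\begin{theorem}\label{thm:var}
Let $c\geq0$, and let $\PP^N$ be probability measures on trajectories with $\PP^N\leq e^{cN+o(N)}\Peq$ along a sequence $N\to\infty$. Then the laws of $\mu^N$ under $\PP^N$ are tight. Every limit point is concentrated on momentum-conserving curves $f$ for which there exist $U$ and $\en\geq\sup_t\cE(f_t)$ with $(f,U)\in\TCRE_T$ and
\begin{align}
\cH(f_0|\m)+\en-\cE(f_0)+\cJ(f,U)&\leq c\;,\label{eq:forward}\\
\cH(f_T|\m)+\en-\cE(f_T)+\Jrev(f,U)&\leq c\;.\label{eq:backward}
\end{align}
If $\PP^N$ is the law of the particle system for some initial distribution, then moreover $\cJ(f,U)=0$.
\end{theorem}

The number $\en$ is the limit of the microscopic energy per particle. The same correction for lost energy appears for Kac's model in \cite{BBBC22}.

\begin{corollary}\label{cor:LD}
For every closed set $\mathcal C\subset D([0,T];\mathcal P(\X))$,
\[
\limsup_{N\to\infty}\frac1N\log\Peq(\mu^N\in\mathcal C)\leq-\inf_{(f,U)\in\TCRE_T,\ f\in\mathcal C}\big\{\cH(f_0|\m)+\cJ(f,U)\big\}\;.
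\]
\end{corollary}

Rate functions of this form were obtained for a discrete velocity model in \cite{Rez98}, and for deterministic hard spheres, for short times and regular paths, in \cite{BGSS23}.

We now outline the proof. As in the entropy method for hydrodynamic limits \cite{KOV89}, we may discard any event whose equilibrium probability is much smaller than $e^{-cN}$. There are three main points.

First, the number of collisions per particle has no a priori bound, and small groups of particles may collide extremely often. By translating isolated particles and pairs, we show that such groups have little influence on long free flights.

Second, we average over the noise in a short time window. The probability of a collision then becomes a delocalised kernel. Sums of this kernel can be replaced by sums of a fuzzy collision kernel of fixed width, simultaneously for all groups of particles. This takes the place of the hypothesis of molecular chaos.

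Third, the chain rule of \cite{EH24} relies on the integrability of the collision rate, which we do not have. Instead we obtain the entropy balance by applying the same estimates to the time-reversed trajectories.

\subsection*{Organisation}
Section~\ref{sec:prelim} contains basic facts on the dynamics and three lemmas on independent random variables. In Section~\ref{sec:apriori} we prove the estimates on collisions and their delocalisation. The variational inequalities and the main theorem are established in Section~\ref{sec:var}. The appendix gives the uniqueness argument used for Theorem~\ref{thm:main}(3).

\section{Preliminaries}\label{sec:prelim}

\subsection{The dynamics}

By Alexander's theorem \cite{Ale75,GST13}, the hard sphere flow is globally defined for a.e.\ initial configuration and preserves Lebesgue measure. For a.e.\ configuration there are finitely many collisions in bounded time, and they are binary, non-grazing and occur at distinct times. For fixed $\xi$ a kick is an affine bijection. Hence the same holds almost surely for our process and for each of its subsystems, and a given time is almost surely not a collision time.

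Trajectories are right-continuous. The $\xi_{i,k}$ can be read off from the trajectory, so all objects introduced below are functions of the trajectory.

The flow preserves $G_N$ and is reversed by $v\mapsto-v$. The kicks are reversible for $G_N$ and commute with $v\mapsto-v$. Therefore, under $\Peq$, the \emph{reversed trajectory} $t\mapsto\big(X_i(T-t),-V_i((T-t)-)\big)_i$ is again an equilibrium process, now with kick times $(0,T)\cap(T+h\Z)$. No argument below depends on such a shift of the kick times.

We fix $c$ and $\PP^N$ as in Theorem~\ref{thm:var}. Constants $C$ may depend on $d,T,c$. A sequence of events $A_N$ is called \emph{rare} if
\[
\limsup_{N\to\infty}\frac1N\log\Peq(A_N)<-c\;.
\]
Finite unions of rare events are rare. Rare events have exponentially small $\PP^N$-probability. Hence, under any coupling of the $\PP^N$, they almost surely occur for only finitely many $N$.

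The \emph{free curve} of particle $i$ from time $s$ starts at $Z_i(s)$, receives the kicks of particle $i$, and ignores all other particles. Inserting the spheres one at a time shows that they are disjoint with $\m^{\otimes N}$-probability at least $(1-CN\eps^d)^N$. Since $N\eps^d=\eps$, we have
\begin{equation}\label{eq:product}
G_N\leq e^{o(N)}\m^{\otimes N}\;.
\end{equation}
At the price of this factor, events after time $s$ can be estimated under the \emph{product law}, for which the $Z_i(s)$ are independent with law $\m$. The free curves are then independent and have law $\m$ at each time.

Number the kicks in $(0,T)$ consecutively and set $b_i=\max_n|\sum_{k\leq n}e^{\gamma hk}\theta\xi_{i,k}|$. Along a free curve, and hence between two collisions,
\begin{equation}\label{eq:free}
|V_i(t)-V_i(s)|\leq C\gamma|V_i(s)|+2b_i\;,\qquad s\leq t\;.
\end{equation}

\begin{lemma}\label{lem:energy}
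There is $K\geq1$ such that outside a rare event, for all $t\in[0,T]$,
\[
\frac1N\sum_ib_i^2\leq\sqrt\gamma\;,\qquad\frac1N\sum_i|V_i(t)|^2\leq K^2\;,
\]
and the energy and momentum of $\mu_t^N$ differ from those of $\mu_0^N$ by at most $C\gamma^{1/4}$.
\end{lemma}

\begin{proof}
The sums defining $b_i$ form a Gaussian martingale of variance at most $C\gamma$. Doob's inequality gives $\E\exp(b_i^2/C\gamma)\leq C$. So the first bound fails with probability at most $C^N\exp(-N/C\sqrt\gamma)$. The initial velocities are independent Gaussians, so $\sum_i|V_i(0)|^2>K^2N/4$ is rare for large $K$. For the free curves from time $0$, the remaining claims follow from \eqref{eq:free}.

Collisions do not affect the evolution of the total momentum. They also preserve the Euclidean norm $|V|$ of the vector of all velocities. By rotation invariance, the conditional law of $|V|$ after a kick depends only on its value before the kick. Thus $t\mapsto|V(t)|$ has the same law as for the free curves.
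\end{proof}

In particular, outside a rare event, $b_i\leq\gamma^{1/8}$ for all but $\gamma^{1/4}N$ particles.

\subsection{Three lemmas on independent variables}

We will twice inspect indices one after another and reject some of them. If each index is rejected with conditional probability at most $p\leq1$, then at least $\eta N$ of $N$ indices are rejected with probability at most $2^Np^{\eta N}$. The first lemma is in the spirit of the deletion method for upper tails, see \cite{JR04}.

\begin{lemma}\label{lem:removal}
For $k\in\N$ and $\eta>0$ there is $a>0$ with the following property. Let $Y_1,\dots,Y_N$ be i.i.d.\ and let $g\geq0$ satisfy $\E g(Y_1,\dots,Y_k)\leq a$. Then, with probability at least $1-e^{-(c+1)N}$, there is a set $S$ of at most $\eta N$ indices such that
\[
\sum_{i_1,\dots,i_k\notin S\ \rm distinct}g(Y_{i_1},\dots,Y_{i_k})\leq\eta N^k\;.
\]
\end{lemma}

\begin{proof}
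We may assume that $g$ is symmetric. Let $g_j$ be obtained from $g$ by integrating out the last $k-j$ variables. Inspect $n=1,\dots,N$ and accept $n$ if
\[
\sum_{i_1<\dots<i_{j-1}<n\ \rm accepted}g_j(Y_{i_1},\dots,Y_{i_{j-1}},Y_n)\leq aL^jN^{j-1}\qquad\text{for }j=1,\dots,k\;.
\]
At every stage, and for $0\leq j\leq k$, the sum of $g_j$ over increasing accepted $j$-tuples is at most $aL^jN^j$. The left-hand side above therefore has conditional expectation at most $aL^{j-1}N^{j-1}$. By Markov's inequality, $n$ is rejected with conditional probability at most $k/L$. Choose $L$ with $2(k/L)^\eta\leq e^{-c-1}$, and then $a$ with $k!\,aL^k\leq\eta$.
\end{proof}

For a kernel $D$ on $\X\times\X$, we denote by $\|D\|_{\sf op}$ its operator norm on $L^2(\m)$.

\begin{lemma}\label{lem:cut}
For $\eta>0$ there is $a>0$ with the following property. Let $z_1,\dots,z_N$ be independent with law $\m$, and let $D$ be a real kernel with
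\[
\|D\|_{\sf op}\leq a\;,\qquad\sup_{z_*}\|D(\cdot,z_*)\|_{L^2(\m)}^2\leq aN\;.
\]
Then, with probability at least $1-e^{-(c+1)N}$, any two disjoint index sets $I,J$ have subsets $I',J'$ such that
\[
|I\setminus I'|+|J\setminus J'|\leq\eta N\;,\qquad\Big|\sum_{i\in I',\,j\in J'}D(z_i,z_j)\Big|\leq\eta N^2\;.
\]
\end{lemma}

\begin{proof}
Let $a\leq3^{-4}$ and fix $I,J$. We first inspect the indices in $J$. Let $u$ be the sum of $\frac1ND(\cdot,z_j)$ over the indices accepted so far. We accept the next index $j$ if $|\langle u,D(\cdot,z_j)\rangle_{L^2(\m)}|\leq\sqrt a$. Each acceptance increases $\|u\|^2$ by at most $(2\sqrt a+a)/N$, so $\|u\|^2\leq3\sqrt a\leq1$ throughout. Hence the function $z_*\mapsto\langle u,D(\cdot,z_*)\rangle$ has norm at most $a$. By Chebyshev's inequality, a rejection has conditional probability at most $a$.

Now let $u$ be the final sum and accept $i\in I$ if $|u(z_i)|\leq a^{1/8}$. A rejection has conditional probability at most $3a^{1/4}$. The sum of $D$ over accepted pairs is at most $a^{1/8}N^2$ in modulus. There are $3^N$ choices of $(I,J)$. So it suffices to take $a^{1/8}\leq\eta$ and $6(3a^{1/4})^\eta\leq e^{-c-1}$.
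\end{proof}

For the third lemma we use Suen's inequality in the form proved by Janson \cite{Jan98}. Consider finitely many events indexed by the vertices of a graph, such that two disjoint families with no edge between them are independent. Let $\lambda$ be the sum of their probabilities. Let $\Delta$ be the sum over edges of the probability that both events occur. Let $\delta$ be the largest sum of probabilities over the neighbours of a vertex. Then
\begin{equation}\label{eq:suen}
\PP(\text{none of the events occurs})\leq\exp\big(-\lambda+e^{2\delta}\Delta\big)\;.
\end{equation}

\begin{lemma}\label{lem:poisson}
Let $(Y_i)_{i\in I}$ be finitely many independent variables. For each unordered pair $ij$, let the event $A_{ij}$ and the bounded variable $\varphi_{ij}$ be determined by $Y_i,Y_j$, with $\varphi_{ij}=0$ outside $A_{ij}$. Assume that $\sum_j\PP(A_{ij})\leq\eta$ for all $i$, and set
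\[
\Lambda^\pm=\sum_{ij}\E(e^{\varphi_{ij}}-1)_\pm\;,\qquad\Delta=\sum_{i,j,k\ \rm distinct}\PP(A_{ij}\cap A_{ik})\;.
\]
Let $A$ be the event that the pairs $ij$ for which $A_{ij}$ occurs are disjoint. Then
\[
\E\Big[\one_A\exp\sum_{ij}\varphi_{ij}\Big]\leq\exp\big(e^{2\eta}\Lambda^+-\Lambda^-+e^{4\eta}\Delta\big)\;.
\]
\end{lemma}

\begin{proof}
Expanding the factors with $\varphi_{ij}>0$ gives
\[
\one_A\exp\sum_{ij}\varphi_{ij}\leq\sum_{\mathcal M}\ \prod_{ij\in\mathcal M}(e^{\varphi_{ij}}-1)_+\prod_{ij\text{ disjoint from }\mathcal M}e^{-(\varphi_{ij})_-}\;,
\]
where $\mathcal M$ runs over all families of disjoint pairs. The factors of the first product are independent of each other and of the second product.

Using independent auxiliary variables, flag each pair with conditional probability $(e^{\varphi_{ij}}-1)_-$. The expectation of the second product is the probability that none of its pairs is flagged. We apply \eqref{eq:suen}, joining two pairs by an edge if they intersect, so that $\delta\leq2\eta$. This bounds the expectation by $\exp(-\Lambda^-+2\eta|\mathcal M|+e^{4\eta}\Delta)$. Summing over $\mathcal M$ and using $1+x\leq e^x$ gives the claim.
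\end{proof}

\section{A priori estimates for the particle system}\label{sec:apriori}

\subsection{Estimates on collisions}

Fix $s\in[0,T)$ and $r>0$. The \emph{isolated motion} of a set of particles is its evolution from time $s$, with the same kicks, when all other particles are removed. Its \emph{exit time} is the first time in $(s,T]$ at which a member collides with a non-member, called the \emph{partner}. The exit time is $+\infty$ if there is no such collision. Until its exit time, a set follows its isolated motion.

A particle is \emph{young} at time $t$ if it has collided during $(s,t)\cap[t-r,t)$. A pair is \emph{disturbed} if its free curves from $s$ first reach distance $\eps$ at some time $t_0\leq T$ and its exit time lies in $[t_0-r,t_0+r]$.

\begin{proposition}\label{prop:collisions}
For every $\eta>0$, all sufficiently small $r>0$ and each $s\in[0,T)$, the following hold outside a rare event.
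\begin{enumerate}
\item[(i)] At most $\eta N$ particles collide during $(s,s+r]\cap[0,T]$.
\item[(ii)] At most $\eta N$ particles have a young partner in their first collision after $s$.
\item[(iii)] Some set of at most $\eta N$ particles intersects every disturbed pair.
\end{enumerate}
\end{proposition}

The proof rests on a product bound for exit times. It uses no information on the motion of the remaining particles except their energy.

\begin{lemma}\label{lem:exit}
Let $C_1,\dots,C_k$ be disjoint sets of one or two particles, and let $u_a(t)$ be the largest speed in the isolated motion of $C_a$. Let $\Theta_a\subset[s,T]$ depend measurably on this motion and be unchanged when the motion is translated in space. Let $A$ be the event that for every $a$ the exit time $t_a$ of $C_a$ lies in $\Theta_a$, the partner lies outside $C_1\cup\dots\cup C_k$, and $\sum_i|V_i(t_a)|^2\leq K^2N$. Then
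\[
\Peq(A)\leq e^{o(N)}\prod_{a=1}^k\Big(C\,\E\int_{\Theta_a}\big(K+u_a(t)\big)\dd t\Big)\;,
\]
where $\E$ refers to the product law and the prefactor is that of \eqref{eq:product}.

Suppose we require in addition that each partner is young and that at most $\delta N$ particles are young at each time $t_a$, where $\delta\leq1$. Then the same bound holds with $C\sqrt\delta$ in place of $C$.
\end{lemma}

\begin{proof}
We prove the second claim. The first follows by the same argument with all particles regarded as young and $\delta=1$.

We work under the product law. Let $y_a$ be the position at time $s$ of one member of $C_a$. Condition on the kicks, the velocities at time $s$, the positions of the particles outside $\bigcup_aC_a$, and the relative positions within each $C_a$. Then $y_1,\dots,y_k$ are independent and uniform on $\T^d$, while $u_a$ and $\Theta_a$ are fixed.

On the event considered, the exit times are distinct. Suppose that $t_1<\dots<t_k$, and let $\Sigma_a$ be the complement of $C_a\cup\dots\cup C_k$. Before $t_a$, no member of $\Sigma_a$ collides with a non-member. So until $t_a$ both $\Sigma_a$ and $C_a$ follow their isolated motions, and that of $\Sigma_a$ depends only on $y_1,\dots,y_{a-1}$. Thus $t_a$ equals the first contact time $\hat t_a(y_1,\dots,y_a)$ of these two isolated motions.

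Let $A_a$ be the set of $(y_1,\dots,y_a)$ for which $\hat t_a\in\Theta_a$ and the following hold at time $\hat t_a$ in the isolated motion of $\Sigma_a$: the particle $j$ that is touched is young, at most $\delta N$ particles are young, and the squared speeds sum to at most $K^2N$. With the chosen order, our event is contained in every $A_a$.

Fix $y_1,\dots,y_{a-1}$, and write the isolated path of a member of $C_a$ as $y_a+Y(t)$. A contact with $j$ at time $t$ means that
\[
y_a=X_j(t)+\eps\omega-Y(t)\qquad\text{for some }\omega\in S^{d-1}\;.
\]
As a map of $(t,\omega)$, the right-hand side is Lipschitz with Jacobian $\frac1N|(V_j-\dot Y)\cdot\omega|$. At the times in question, the Cauchy--Schwarz inequality gives
\[
\frac1N\sum_{j\text{ young}}\big(|V_j|+u_a\big)\leq\sqrt\delta\,(K+u_a)\;.
\]
By the area formula, the image of $\one_{A_a}\dd y_a$ under $\hat t_a$ is therefore at most $\rho_a(t)\dd t$, where $\rho_a=C\sqrt\delta(K+u_a)\one_{\Theta_a}$. This bound does not depend on $y_1,\dots,y_{a-1}$.

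Integrating over $y_k,\dots,y_1$ in this order, we bound the conditional probability by
\[
\int_{t_1<\dots<t_k}\rho_1(t_1)\cdots\rho_k(t_k)\dd t_1\cdots\dd t_k\;.
\]
The sum of these bounds over all orders of the exit times is $\prod_a\int\rho_a$. Its factors are independent under the product law, and the claim follows from \eqref{eq:product}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collisions}]
We may assume the energy bound of Lemma~\ref{lem:energy}. Given disjoint sets with finite exit times, join each of them to the set containing its partner, if there is one. Every subgraph of this graph has at most as many edges as vertices, so the graph is $3$-colourable. Hence there is a subfamily containing at least one third of the sets, all of whose partners lie outside the subfamily.

(i) Apply Lemma~\ref{lem:exit} to $k=\lceil\eta N/3\rceil$ single particles, with $\Theta_a=(s,s+r]\cap[0,T]$. Summing over the choice of the particles gives the bound $e^{o(N)}2^N(Cr)^k$. This suffices for small $r$.

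(ii) Let $\delta\in(0,1)$. Apply (i) on a grid of mesh $r$. For small $r$ it shows that, outside a rare event, at most $\delta N$ particles are young at any time. The second part of the lemma, with $\Theta_a=[s,T]$ and the same $k$, gives the bound $e^{o(N)}2^N(C\sqrt\delta)^k$. We choose first $\delta$ and then $r$.

(iii) For a pair, let $\Theta=[t_0-r,t_0+r]\cap[s,T]$ if its free curves start at distance larger than $\eps$ and first touch at $t_0\leq T$. Otherwise let $\Theta=\emptyset$. Let $\bar w$ be the largest speed along the two free curves, so that $\E\bar w^2\leq C$. Given velocities and kicks, the curves touch with probability at most $C\bar w/N$.

Before $t_0$ we have $u(t)\leq\bar w$. After $t_0$, collisions preserve the energy of the pair, and a kick replaces its mean by a convex combination of its previous value and $d$. So for $t>t_0$ the conditional mean of $u(t)$, given the past at $t_0$, is at most $C(1+\bar w)$. Consequently
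\[
\E\int_\Theta(K+u)\dd t\leq\frac{Cr}N\,\E\big[(1+\bar w)\bar w\big]\leq\frac{Cr}N\;.
\]
The union of a maximal family of disjoint disturbed pairs intersects every disturbed pair. If it has more than $\eta N$ members, the event of Lemma~\ref{lem:exit} occurs for some $k=\lceil\eta N/6\rceil$ pairs. The probability of this is at most
\[
e^{o(N)}\frac{N^{2k}}{k!}\Big(\frac{Cr}N\Big)^k\leq e^{o(N)}\Big(\frac{Cr}\eta\Big)^k\;,
\]
which again suffices for small $r$.
\end{proof}

\subsection{Delocalisation of collisions}

Fix $R\geq1$ and a time window $[s,s+\tau]\subset[0,T]$ with $\tau\leq1/(16R)$. In this subsection constants may also depend on $R$ and on test functions.

Consider two independent free curves started at time $s$ from $z=(x,v)$ and $z_*=(x_*,v_*)$. We say that they \emph{meet} if they start at distance larger than $\eps$ and reach distance $\eps$ within the window. We then denote the first such time by $s+t$, and the unit vector from the first curve to the second by $\omega$. For smooth $\chi$ on $[0,\tau]\times S^{d-1}$ we put
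\[
q^\chi(z,z_*)=\E_{z,z_*}\big[\chi(t,\omega);\text{ the curves meet}\big]\;,\qquad q=q^1\;.
\]
We compare $Nq^\chi$ with the fuzzy collision kernel
\[
p^\chi_L(z,z_*)=\int_0^\tau\!\!\int_{S^{d-1}}\chi(t,\omega)\,B\,k_L(x_*+tv_*-x-tv)\dd\omega\dd t\;,
\]
where $k_L$ is the Fej\'er kernel of order $L$ on $\T^d$. All these kernels are set to zero unless $|v|,|v_*|\leq R$.

\begin{lemma}\label{lem:kernel}
We have
\begin{align}
\lim_{L\to\infty}\limsup_{N\to\infty}\|Nq^\chi-p_L^\chi\|_{\sf op}&=0\;,\label{eq:op}\\
\lim_{N\to\infty}\sup_{z_*}N\int q(z,z_*)^2\dd\m(z)&=0\;.\label{eq:L2}
\end{align}
\end{lemma}

The first claim is a form of the averaging lemma \cite{GLPS88}. The second is the only place where the lower bound on $\gamma$ in \eqref{ass:noise} is used.

\begin{proof}
Put $y=x_*-x$ and $w=v-v_*$. Write the relative position at time $s+t$ as $y-P(t)$, and let $\beta=\sup_t|\dot P(t)-w|$. By \eqref{eq:free}, $\E\beta^2\leq C\gamma$.

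At a meeting we have $y=P(t)+\eps\omega$. Fix the kicks and consider the measure $N\dd y$ on the set of $y$ that lead to a meeting. By the area formula, its image under $y\mapsto(t,\omega)$ has density
\begin{equation}\label{eq:tube}
(\dot P(t)\cdot\omega)_+\,\one\{(t,\omega)\text{ is a first contact}\}\leq2R+\beta\;.
\end{equation}
Suppose that $\beta\leq1$ and $w\cdot\omega>\beta$. For $t'<t$, the vector $\eps\omega+P(t)-P(t')$ has length less than $1/2$, and its component along $\omega$ exceeds $\eps$. So $(t,\omega)$ is a first contact. It follows that in all cases the density \eqref{eq:tube} differs from $B=(w\cdot\omega)_+$ by at most $C\beta$.

\emph{Proof of \eqref{eq:op}.} Both kernels depend on the positions only through $y$. The operator norm of their difference is thus at most the supremum over $\nu\in\Z^d$ of the Gaussian $L^2$-norm in $(v,v_*)$ of its $\nu$-th Fourier coefficient. Uniformly in $\nu$, the coefficient of $Nq^\chi$ is
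\begin{equation}\label{eq:fourier}
\E\int_0^\tau\!\!\int\chi\,B\,e^{-2\pi i\nu\cdot(P(t)+\eps\omega)}\dd\omega\dd t+O(\sqrt\gamma)\;.
\end{equation}
For fixed $\nu$ this converges uniformly to $a_\nu(w)=\int_0^\tau\!\int\chi Be^{-2\pi it\nu\cdot w}\dd\omega\dd t$. The coefficient of $p_L^\chi$ is $\hat k_L(\nu)a_\nu(w)$, where $0\leq\hat k_L\leq1$ and $\hat k_L(\nu)\to1$ as $L\to\infty$. This settles any finite set of frequencies.

For the others, write $\nu\cdot w=\nu\cdot\dot P+O(|\nu|\beta)$ and integrate by parts to get
\[
|\nu\cdot w|\,\Big|\int_0^\tau\chi\,e^{-2\pi i\nu\cdot P(t)}\dd t\Big|\leq C(1+|\nu|\beta)\;.
\]
Hence \eqref{eq:fourier} and $a_\nu$ are both bounded by
\[
C\min\Big\{1,\frac{|\nu|^{-1}+\sqrt\gamma}{|w\cdot\nu|/|\nu|}\Big\}+C\sqrt\gamma\;.
\]
The variable $w\cdot\nu/|\nu|$ is Gaussian with variance $2$. So the $L^2$-norm of this bound tends to zero as $|\nu|,N\to\infty$.

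\emph{Proof of \eqref{eq:L2}.} Fix $t_1\in(0,\tau)$ and $\Gamma\geq1$. Write $q=q_1+q_2$, where $q_2$ is the probability of a meeting with $t\geq t_1$ and $\beta\leq\Gamma\sqrt\gamma$. By \eqref{eq:tube},
\[
N\int q\dd y\leq C\tau\;,\qquad N\int q_1\dd y\leq C(t_1+\Gamma^{-1})\;.
\]
Represent $y$ in $[-\frac12,\frac12)^d$. For large $N$, a meeting counted in $q_2$ satisfies $|y-tw|\leq2\Gamma\sqrt\gamma$. This confines $t$ to a deterministic subinterval of $[t_1,\tau]$ of length at most $\min\{1,4\Gamma\sqrt\gamma/|w|\}$. A grid of mesh $\eps/(|w|+\Gamma\sqrt\gamma)$ in this interval has at most $C\Gamma\sqrt\gamma/\eps$ points, and $|y-P(t')|\leq2\eps$ at one of its points $t'$.

The vector $P(t')$ is Gaussian. The kicks before time $s+t_1/2$ alone give it covariance at least $C^{-1}\gamma t_1^3\,{\sf id}$. Therefore
\[
\sup q_2\leq C\Gamma\,t_1^{-3d/2}\big(\eps/\sqrt\gamma\big)^{d-1}\longrightarrow0\;.
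\]
Since $q^2\leq q_1+q\sup q_2$, we conclude by letting $N\to\infty$ and then $t_1\to0$, $\Gamma\to\infty$.
\end{proof}

We now deduce the factorisation of the collision rate. Its essential feature is that the groups of particles may be chosen after the configuration has been observed. For index sets $I=I_N$, we write $I\to g$ if $\frac1N\sum_{i\in I}\delta_{Z_i(s)}$ converges weakly to a measure with Lebesgue density $g$.

\begin{proposition}\label{prop:chaos}
Under any coupling of the $\PP^N$, the following holds almost surely. Along any subsequence, let $I\to g$ and $J\to\bar g$ be sets of particles with speeds at most $R$ at time $s$. Write $Z_i=Z_i(s)$ and assume that
\begin{equation}\label{eq:degree}
\sum_{j\in I\cup J}q(Z_i,Z_j)\leq1\qquad\forall i\in I\cup J\;.
\end{equation}
Then for every continuous $\Psi$,
\begin{multline}\label{eq:chaos}
\frac1N\sum_{i\in I,\,j\in J}\E_{Z_i,Z_j}\big[\Psi(t,\omega,Z_i,Z_j);\text{\rm\ the curves meet}\big]\\
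\longrightarrow\int_{\{t\leq\tau\}}\Psi(t,\omega,z,z_*)\,g(z)\bar g(z_*)\,B\dd\sigma\;,
\end{multline}
where $z=(x-tv,v)$ and $z_*=(x-tv_*,v_*)$ on the right-hand side.
\end{proposition}

\begin{proof}
Take a countable, uniformly dense family of smooth functions $\chi$ that contains $1$. Given $\chi$ and a rational $\eta>0$, Lemma~\ref{lem:kernel} shows that for each sufficiently large $L$ the kernel $D=Nq^\chi-p_L^\chi$ satisfies the hypotheses of Lemma~\ref{lem:cut} for large $N$. By \eqref{eq:product}, failure of the conclusion is rare. We fix a sample for which each of these countably many conclusions holds for large $N$. In the first three steps $\Psi=\chi$.

(1) \emph{Disjoint sets, bounded densities.} Take $I',J'$ from Lemma~\ref{lem:cut}. By \eqref{eq:degree}, passing to $I',J'$ changes the left-hand side of \eqref{eq:chaos} by $O(\eta)$. Replacing $Nq^\chi$ by $p_L^\chi$ changes it by at most $\eta$ more. Along any subsequence on which $I'\to g'$ and $J'\to\bar g'$, the resulting sum converges to $\iint p_L^\chi g'\bar g'$.

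We have $g'\leq g$ and $\bar g'\leq\bar g$, with a loss of mass of at most $\eta$. The integral of $|p_L^\chi|$ in either variable is bounded uniformly in $L$. As $g,\bar g$ are bounded, the limit equals $\iint p_L^\chi g\bar g+O(\eta)$, uniformly in $L$. Since $k_L$ is an approximate identity, letting $L\to\infty$ and then $\eta\to0$ gives \eqref{eq:chaos}.

(2) \emph{Disjoint sets, general densities.} For $\Gamma>0$ there are subsets of $I,J$ that converge to $g\wedge\Gamma$, $\bar g\wedge\Gamma$. To construct them, keep the appropriate number of particles in each cell of a partition with null boundaries, and refine the partition slowly. By \eqref{eq:degree}, the omitted particles contribute at most
\[
\|\chi\|_\infty\int\big[(g-\Gamma)_++(\bar g-\Gamma)_+\big]+o(1)\;.
\]
Apply (1) and let $\Gamma\to\infty$. For $\chi=1$, monotone convergence shows that the right-hand side of \eqref{eq:chaos} is at most $1$. For general $\chi$ we can then use dominated convergence.

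(3) \emph{General sets.} Let $A$ contain each index independently with probability $1/2$. By Hoeffding's inequality, $I\cap A\to g/2$ and $J\setminus A\to\bar g/2$ for almost every sequence of choices. Apply (2) to these sets and average over $A$, using bounded convergence. Both sides acquire the factor $1/4$, because the terms with $i=j$ vanish.

(4) \emph{General $\Psi$.} Let $\alpha,\alpha_*:\X\to[0,1]$ be continuous. Apply (3) to the subsets on which $\alpha>u$ and $\alpha_*>u_*$. For all but countably many $u,u_*$ they converge to $g\one_{\{\alpha>u\}}$ and $\bar g\one_{\{\alpha_*>u_*\}}$. Integrating over $u,u_*$ gives the claim for $\Psi=\chi(t,\omega)\alpha(z)\alpha_*(z_*)$. Both sides of \eqref{eq:chaos} are bounded by the supremum of $|\Psi|$ on a fixed compact set, so the Stone--Weierstrass theorem completes the proof.
\end{proof}

Next we find large groups of particles to which this applies. A \emph{dyadic interval of order $n$} is an interval between two consecutive multiples of $T2^{-n}$. Let $[s,s']$ be such an interval. We divide it into windows $[t_l,t_l+\tau]$, where $\tau=T2^{-n'}$ and $n'\geq n$. Given a set $S$ of particles, put
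\begin{equation}\label{eq:Il}
I_l=\big\{i\notin S:\ i\text{ has no collision in }(s,t_l]\text{ and }|V_i(t_l)|\leq R\big\}\;.
\end{equation}
Let $q_l$ be the kernel $q$ for the $l$-th window. Let $q_l^{(2)}(z;z',z'')$ be the probability that the free curve from $z$ meets those from both $z'$ and $z''$ in this window, set to zero if a speed exceeds $R$. Finally, let $\Delta_l$ be the sum of $q_l^{(2)}$ over the states at time $t_l$ of all triples of distinct particles in $I_l$.

\begin{proposition}\label{prop:good}
Let $\eta\in(0,1]$. If $\tau$ is small enough, then outside a rare event there is a set $S$ with $|S|\leq\eta N$ such that:
\begin{enumerate}
\item[(a)] $\sum_{j\in I_l}q_l\big(Z_i(t_l),Z_j(t_l)\big)\leq\eta$ for all $l$ and all $i\in I_l$;
\item[(b)] $\sum_l\Delta_l\leq\eta N$;
\item[(c)] if the free curves of two members of $I_l$ meet in the $l$-th window, then these particles collide at that moment, and for both it is the first collision after $s$.
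\end{enumerate}
\end{proposition}

\begin{proof}
For three free curves from $s$, with states $z_l,z_l',z_l''$ at time $t_l$, define
\begin{align*}
g_2&=N\sum_lq_l(z_l,z_l')^2\;,\\
g_3&=N^2\sum_l\big[q_l(z_l,z_l')q_l(z_l,z_l'')+q_l^{(2)}(z_l;z_l',z_l'')\big]\;.
\end{align*}
Under the product law, $\E g_2\to0$ for fixed $\tau$ by \eqref{eq:L2}. Given all velocities and kicks and the position of the first curve, the two meetings in $q_l^{(2)}$ are independent. So by \eqref{eq:tube} each window contributes at most $C\tau^2$ to $\E g_3$, and $\E g_3\leq C\tau$.

For small $\tau$ we can thus apply Lemma~\ref{lem:removal} to $g_2$ and to $g_3$, with $\eta^3/10$ in place of $\eta$. After removing the two resulting sets, (b) holds. Moreover, the squares of the sums in (a) add up, over $l$ and $i$, to at most $\eta^3N/5$. Hence (a) fails for at most $\eta N/5$ particles, and we remove these too. Finally we remove the set given by Proposition~\ref{prop:collisions}(iii) with $\eta/2$ and $r=\tau$. Removing particles preserves (a) and (b), and at most $\eta N$ are removed in total.

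Suppose that two members of $I_l$ meet at time $t_0\in(t_l,t_l+\tau]$. This is the first contact of their free curves from $s$. Their exit time is larger than $t_l\geq t_0-\tau$. As the pair is not disturbed, the exit time is larger than $t_0$. This proves (c).
\end{proof}

\section{Variational characterisation of the limit}\label{sec:var}

\subsection{The variational inequalities}

We prove Theorem~\ref{thm:var} in six steps. We first construct the limiting density and collision rate and bound their cost. We then show that time reversal leads to the same collision rate, and use this to obtain the transport collision rate equation.

\medskip
\textbf{Step 1: Compactness.}

Let $\eta>0$. Apply Proposition~\ref{prop:collisions}(i) on a grid of mesh $r$, together with \eqref{eq:free} and Lemma~\ref{lem:energy}. Outside a rare event, the bounded Lipschitz distance between $\mu_s^N$ and $\mu_t^N$ is at most $C(\eta+r+\gamma^{1/4})$ whenever $|t-s|\leq r$. The energy bound confines $\mu_t^N$ to a compact set. Hence the laws of $\mu^N$ are tight, and all limits are continuous curves.

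Take a subsequence along which the laws converge. By Skorokhod's theorem we can couple the trajectories so that almost surely $\mu^N\to f$, uniformly in time. We will use only countably many rare events, for the trajectories and for their reversals. We fix a sample for which each of them occurs finitely often. From now on we may extract further subsequences that depend on the sample, since this does not change $f$. By Lemma~\ref{lem:energy}, $f$ conserves momentum, and we may assume that $\cE(\mu_t^N)\to\en\geq\cE(f_t)$ for all $t$.

For $\psi\in C_0(\X)$ and $a\in[0,1)$ set
\[
\cS^N_t(\psi,a)=\int\Big(\psi+\frac a2|v|^2\Big)\dd\mu_t^N-\log\int e^{\psi+a|v|^2/2}\dd\m\;.
\]
By \eqref{eq:product},
\begin{equation}\label{eq:static}
\E^N_{\sf eq}\exp\big(N\cS_t^N(\psi,a)\big)\leq e^{o(N)}\;.
\end{equation}
So $\cS_t^N(\psi,a)>c+\delta$ is rare for every $\delta>0$. By the variational formula for the entropy, the supremum of $\lim_N\cS^N_t(\psi,a)$ over a countable dense set of $\psi$ is $\cH(f_t|\m)+a(\en-\cE(f_t))$. Taking the supremum over rational $a$, we find for all dyadic times $t$ that
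\[
\cS_t:=\cH(f_t|\m)+\en-\cE(f_t)\leq c\;.
\]
By lower semicontinuity, $\cH(f_t|\m)\leq c$ for every $t$. Thus the $f_t$ form a tight and uniformly integrable family of densities.

\medskip
\textbf{Step 2: The collision rate.}

Let $\lfloor t\rfloor_n$ be the largest multiple of $T2^{-n}$ that does not exceed $t$. We define the \emph{level} of particle $i$ at time $t$ by
\[
\kappa_i(t)=\min\big\{n\geq0:\ i\text{ has no collision in }(\lfloor t\rfloor_n,t)\big\}\;.
\]
Let $\hat\Omega=\N_0^2\times\Omega$, and extend $\sigma$ to $\hat\Omega$ by the counting measure. We define a measure $\hat U^N$ on $\hat\Omega$ as follows. For each collision and both orders $(i,j)$ of the colliding pair, it gives mass $1/N$ to the point
\[
\big(\kappa_i(t),\kappa_j(t),t,x,V_i(t-),V_j(t-),\omega\big)\;.
\]
Here $t$ is the time of the collision, $x$ is the contact point, and $\omega=(X_j-X_i)/\eps$. This measure is \emph{symmetric}, meaning invariant under $(\kappa,\kappa_*,v,v_*,\omega)\mapsto(\kappa_*,\kappa,v_*,v,-\omega)$.

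In each dyadic interval of order $n$, a particle enters at most one collision with level at most $n$. By \eqref{eq:free} and Lemma~\ref{lem:energy}, the restriction of $\hat U^N$ to $\{\kappa,\kappa_*\leq n\}$ therefore has bounded mass and bounded second moments. After extraction, all these restrictions converge weakly to those of a measure $\hat U$, whose total mass may be infinite.

For each $n$ choose $\eta_n\leq4^{-n}$ so small that there are at most $\exp(4^{-n}N)$ sets of at most $\eta_nN$ particles. Put $R_n=2^n$. Choose $\tau_n$ so that Proposition~\ref{prop:good} applies with $\eta_n,R_n$ in all dyadic intervals of order $n$. This yields sets $I_l$ for all windows of length $\tau_n$ in $[0,T]$. After a diagonal extraction we have two further families of limits.
\begin{itemize}
\item The part of $\hat U^N$ that comes from the collisions in Proposition~\ref{prop:good}(c) converges weakly to a measure $W^n$.
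\item The set of members of $I_l$ with level $\kappa$ at time $t_l$ converges to a density bounded by $f_{t_l}$. For $t\in[t_l,t_l+\tau_n)$, let $g_t^n(\kappa,\cdot)$ be this density transported freely from $t_l$ to $t$. It vanishes for $\kappa>n$.
\end{itemize}

In a dyadic interval of order $n$, at most $C4^{-n}N$ particles are excluded from some $I_l$ because they lie in $S$ or become too fast before their first collision. This follows from \eqref{eq:free}, Lemma~\ref{lem:energy} and Chebyshev's inequality, and $C$ does not depend on $n$. A collision with both levels at most $n$ contributes to $W^n$ unless it involves such a particle. Hence
\begin{equation}\label{eq:W}
W^n\leq\hat U\one_{\{\kappa,\kappa_*\leq n\}}\;,\qquad\big\|\hat U\one_{\{\kappa,\kappa_*\leq n\}}-W^n\big\|_{\sf TV}\leq C2^{-n}\;.
\end{equation}

By Proposition~\ref{prop:collisions}(i), the fraction of particles that collide in a given dyadic interval of order $n$ is asymptotically at most some $\delta_n$, with $\delta_n\to0$. Let $t$ lie in the $l$-th window. Members of $I_l$ that do not collide up to time $t$ keep their level, and all but $o(N)$ of them move freely up to an error $o(1)$. So any vague limit point of the empirical measure of $(\kappa_i(t),Z_i(t))$ is within $2\delta_n+C4^{-n}$ of $g_t^n$ in total variation. This holds for every $n$. Hence that empirical measure converges to a probability density $\hat f_t$ on $\N_0\times\X$, and
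\begin{equation}\label{eq:g}
\sup_{t<T}\|g_t^n-\hat f_t\|_{L^1}\longrightarrow0\;,\qquad\sum_\kappa\hat f_t(\kappa,\cdot)=f_t\;.
\end{equation}

\medskip
\textbf{Step 3: The cost at fixed resolution.}

Fix $n$, write $\eta=\eta_n$, and let $\varphi\in C_c(\hat\Omega)$ be symmetric. We return for a moment to the random trajectories. Let $\mathbf S$ be a \emph{deterministic} choice of a set of at most $\eta N$ particles for each dyadic interval of order $n$. The corresponding set $I_l$ in \eqref{eq:Il} is determined by the trajectory up to time $t_l$.

For $i,j\in I_l$, let $A_{ij}$ be the event that their free curves meet in the $l$-th window, at time $t_l+t$ and in direction $\omega$. On $A_{ij}$, let $\varphi_{ij}$ be the average of
\[
\varphi(\kappa_i,\kappa_j,t_l+t,x,V_i,V_j,\omega)\quad\text{over}\quad x\in\{X_i+tV_i,\ X_j+tV_j\}\;,
\]
where levels and states are taken at time $t_l$. Outside $A_{ij}$ put $\varphi_{ij}=0$. Let $\Lambda_l^\pm$ and $\Delta_l$ be the quantities of Lemma~\ref{lem:poisson}, computed conditionally on the past at $t_l$. Let $E_l$ be the event that Proposition~\ref{prop:good}(a) holds for this $l$ and that the meeting pairs are disjoint. Set
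\[
M(\mathbf S)=\prod_l\one_{E_l}\exp\Big(\sum_{ij\subset I_l}\varphi_{ij}-e^{2\eta}\Lambda_l^++\Lambda_l^--e^{4\eta}\Delta_l\Big)\;,\qquad M=\sum_{\mathbf S}M(\mathbf S)\;.
\]
For the particle dynamics, Lemma~\ref{lem:poisson} applied in one window after another gives $\E[M(\mathbf S)|Z(0)]\leq1$. By the choice of $\eta_n$, we get $\E[M|Z(0)]\leq\exp(2^{-n}N)$. Together with \eqref{eq:static}, this shows that the event
\[
\cS_0^N(\psi,a)+\frac1N\log M>c+2^{1-n}
\]
is rare. If $\PP^N$ is itself a law of the particle system, then also the event $\frac1N\log M>2^{1-n}$ has exponentially small $\PP^N$-probability. We include these events, for countable dense families of $\varphi,\psi,a$, among those discarded in Step 1. Below, $c'$ stands for $c-\cS_0$. When $\PP^N$ is a law of the particle system, the same statements also hold with $c'=0$.

On our sample we bound $M$ from below by $M(\mathbf S)$, where $\mathbf S$ consists of the sets chosen in Step 2. By Proposition~\ref{prop:good}, all $E_l$ occur and $\sum_l\Delta_l\leq2^{-n}N$. By part (c) of that proposition, \eqref{eq:free} and Lemma~\ref{lem:energy},
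\[
\frac2N\sum_l\sum_{ij\subset I_l}\varphi_{ij}\longrightarrow\int\varphi\dd W^n\;.
\]
Write $g^n_*=g^n_t(\kappa_*,x,v_*)$. Proposition~\ref{prop:chaos}, applied in each window to each pair of levels, shows that $g^ng^n_*B$ is integrable and that
\[
\frac2N\sum_l\Lambda_l^\pm\longrightarrow\int(e^\varphi-1)_\pm\,g^ng^n_*B\dd\sigma\;.
\]
Put $\zeta_n(p)=e^{2\eta_n}(e^p-1)_+-(e^p-1)_-$. Passing to the limit in $N$ and optimising over $\psi,a$, we obtain
\begin{equation}\label{eq:dual}
\int\varphi\dd W^n-\int\zeta_n(\varphi)\,g^ng^n_*B\dd\sigma\leq2c'+C2^{-n}\;.
\end{equation}

\medskip
\textbf{Step 4: Passing to the limit.}

Both measures in \eqref{eq:dual} are finite and symmetric. The inequality therefore extends to all bounded symmetric Borel functions $\varphi$. Testing with large multiples of the indicator of a symmetric null set shows that $W^n\ll\sigma$. By \eqref{eq:W} also $\hat U\ll\sigma$, and we identify these measures with their densities.

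Now choose $\varphi$ as a pointwise maximiser with values in $[-\Gamma,\Gamma]$, and let $\Gamma\to\infty$. This gives
\[
\int\sup_{p\in\R}\big\{pW^n-\zeta_n(p)\,g^ng^n_*B\big\}\dd\sigma\leq2c'+C2^{-n}\;.
\]
The integrand is non-negative and $\zeta_n(p)\to e^p-1$. By \eqref{eq:W} and \eqref{eq:g}, along a subsequence $W^n\to\hat U$ and $g^ng^n_*\to\hat f\hat f_*$ almost everywhere. Fatou's lemma yields
\begin{equation}\label{eq:marked}
\frac12\int_{\hat\Omega}\Phi\big(\hat U\big|\hat f\hat f_*B\big)\dd\sigma\leq c'\;.
\end{equation}
We define $U=\sum_{\kappa,\kappa_*}\hat U$ and $U^{\leq n}=\sum_{\kappa,\kappa_*\leq n}\hat U$. As a supremum of linear functions, $\Phi$ is subadditive. So \eqref{eq:marked} shows that $U$ is finite a.e.\ and that $\cJ(f,U)\leq c'$. This proves \eqref{eq:forward} and the last assertion of the theorem.

\medskip
\textbf{Step 5: Time reversal.}

The laws of the reversed trajectories satisfy the hypothesis of the theorem with the same $c$. We apply Steps 2--4 to them and transform the result back by
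\[
(t,x,v,v_*,\omega)\mapsto(T-t,x,-v',-v'_*,\omega)\;.
\]
This map preserves $\sigma$ and $B$. We obtain densities $\tilde U^{\leq n}\uparrow\tilde U$ on $\Omega$ with $\Jrev(f,\tilde U)\leq c-\cS_T$. Here $\tilde U^{\leq n}$ is the limit of those collisions that are, for both particles, the \emph{last} in a dyadic interval of order $n$. By comparison, $U^{\leq n}$ is the limit of those that are the \emph{first} for both. We claim that $U=\tilde U$, which proves \eqref{eq:backward}.

Fix $n$ and $\eta>0$. The density $U^{\leq n}$ is integrable, and by \eqref{eq:marked} it vanishes where $B=0$. So there is $R\geq1$ such that it gives mass less than $\eta$ to the closed set
\[
\{|v|\geq R\}\cup\{|v_*|\geq R\}\cup\{(v-v_*)\cdot\omega\leq1/R\}\;.
\]
Take $r\leq1/(16R)$ such that Proposition~\ref{prop:collisions}(iii) holds with $2^{-n}\eta$ at all dyadic times of order $n$. Among the collisions that contribute to $U^{\leq n}$, discard those in the set above, those of a disturbed pair, and those involving a particle with $b_i>\gamma^{1/8}$. The discarded mass is at most $3\eta+o(1)$.

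Consider a remaining collision, at time $t_0$. Neither particle collides with a third one in $(t_0,t_0+r]$. Nor do the two collide with each other again in this interval when $N$ is large. Indeed, by \eqref{eq:free} they separate in direction $\omega$ at speed at least $1/R-o(1)$, and their relative displacement stays below $1/4$. So the collision contributes to $\tilde U^{\leq n'}$ as soon as $T2^{-n'}\leq r$. Hence
\[
\|(U^{\leq n}-\tilde U^{\leq n'})_+\|_{L^1}\leq3\eta\;.
\]
As $n$ and $\eta$ are arbitrary, $U\leq\tilde U$. The same argument for the reversed trajectories gives $\tilde U\leq U$.

\medskip
\textbf{Step 6: The transport collision rate equation.}

Set
\[
f^n=\sum_{\kappa\leq n}\hat f\;,\qquad U^{-,n}=\sum_{\kappa\leq n}\ \sum_{\kappa_*\geq0}\int\hat U\dd v_*\dd\omega\;,
\]
so that $U^{-,n}\uparrow U^-$. Let $[s,s']$ be a dyadic interval of order $n$. In a collision during this interval with $\kappa\leq n\leq n'<\kappa_*$, the partner is young for $r=T2^{-n'}$. By Proposition~\ref{prop:collisions}(ii), the asymptotic mass of such collisions tends to zero as $n'\to\infty$. Therefore, on $[s,s']$, the density $U^{-,n}$ is the limiting distribution of time, position and incoming velocity over \emph{all} first collisions after $s$.

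By \eqref{eq:free} and Lemma~\ref{lem:energy}, the coordinates $(X_i(t)-tV_i(t),V_i(t))$ are constant until the first collision, up to an error whose average over $i$ vanishes. Splitting the particles according to whether they have collided since $s$, we obtain
\begin{equation}\label{eq:survivors}
(f_t^n)^\#=f_s^\#-\int_s^t(U^{-,n})^\#\;,\qquad s\leq t<s'\;.
\end{equation}
In the same coordinates, consider the particles that do not collide at all in $(s,s')$. Computing their limiting density forwards and backwards in time gives
\begin{equation}\label{eq:both}
f_s^\#-\int_s^{s'}(U^{-,n})^\#=f_{s'}^\#-\int_s^{s'}(U^{+,n})^\#\;.
\end{equation}
Here $U^{+,n}$ is the limiting distribution of time, position and outgoing velocity over all last collisions before $s'$. By Step 5, $U^{+,n}\uparrow\tilde U^+=U^+$. Summing \eqref{eq:both}, we get for dyadic $t$ and large $n$
\begin{equation}\label{eq:sum}
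f_t^\#+\int_0^t(U^{-,n})^\#=f_0+\int_0^t(U^{+,n})^\#\quad\text{a.e.}
\end{equation}

It remains to show that these integrals stay finite as $n\to\infty$. Put
\[
\nu_f=\int f_*B\dd v_*\dd\omega\;,\qquad\varrho=\sum_{\kappa,\kappa_*}\int\Phi\big(\hat U\big|\hat f\hat f_*B\big)\dd v_*\dd\omega\;.
\]
We have $\int_{\T^d}\nu_f\dd x\leq C(1+|v|)$, and $\varrho$ is integrable by \eqref{eq:marked}. So both are integrable along a.e.\ characteristic. The inequality $u\leq2r+\Phi(u|r)$ gives $U^{-,n}\leq2\nu_ff^n+\varrho$.

Take the version of $(f^n)^\#$ defined by \eqref{eq:survivors}. On a.e.\ characteristic it is bounded, and by \eqref{eq:both} it only jumps upwards. Hence
\[
(f_t^n)^\#\leq f_T^\#+\int_t^T(U^{-,n})^\#\leq f_T^\#+\int_t^T(2\nu_ff^n+\varrho)^\#\;.
\]
Gronwall's inequality now gives, on a.e.\ characteristic and for all $n$,
\[
\int_0^T(U^{-,n})^\#\leq\Big(f_T^\#+\int_0^T\varrho^\#\Big)\exp\Big(2\int_0^T\nu_f^\#\Big)<\infty\;.
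\]
By monotone convergence in \eqref{eq:sum}, the functions $(U^\pm)^\#$ are integrable on a.e.\ characteristic, and \eqref{eq:TCRE} holds at dyadic times.

The right-hand side of \eqref{eq:TCRE} is continuous in $t$ for a.e.\ $z$. By the uniform integrability from Step 1 and Vitali's theorem, it is continuous in $L^1(\X)$. Since $f$ is weakly continuous, \eqref{eq:TCRE} holds for all $t$, and $f\in C([0,T];L^1(\X))$. This completes the proof of Theorem~\ref{thm:var}.\qed

\subsection{Derivation of the Boltzmann equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell_N=\frac1N\log(\dd F^N/\dd G_N)$. Under $F^N$ its mean is $\frac1N\cH(F^N|G_N)$, and its negative part has mean at most $1/N$.

(1) We have $F^N(\ell_N>c)\leq C_0/c$, with $C_0$ independent of $c$ and $N$. For large $c$, condition $F^N$ on $\{\ell_N\leq c\}$. This changes the law of the process by at most $C_0/c$ in total variation. Theorem~\ref{thm:var} applies to the conditioned process and gives $\cJ(f,U)=0$, that is, $U=ff_*B$. Letting $c\to\infty$ proves the claim.

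(2) Let $c=\cH(f_0|\m)$ and $\delta>0$. By \eqref{eq:static},
\[
F^N\big(\ell_N\leq\cS_0^N(\psi,0)-\delta\big)\leq e^{-\delta N+o(N)}\;.
\]
Optimising over $\psi$ and using $\mu_0^N\to f_0$, we see that $\ell_N\geq c-2\delta$ with probability tending to one. The mean of $\ell_N$ tends to $c$, so $\ell_N\to c$ in probability. After conditioning on an event of probability tending to one, we may thus assume that $F^N\leq e^{cN+o(N)}G_N$.

Apply Theorem~\ref{thm:var} on $[0,t]$, for $t$ in a countable dense set that contains no kick times. Inequality \eqref{eq:forward} forces $\en=\cE(f_0)$, and hence $\cE(f_t)\leq\cE(f_0)$. Since $U=ff_*B$, inequality \eqref{eq:backward} becomes
\[
\cH(f_t|\m)+\cE(f_0)-\cE(f_t)+\int_0^t\cD(f_s)\dd s\leq\cH(f_0|\m)\;.
\]
This is the entropy inequality in \eqref{eq:ineqs}. Both inequalities extend to all $t$, because $\cE$ and $\cH$ are lower semicontinuous on sets of bounded energy.

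(3) By (2) and Lemma~\ref{lem:unique} below, the only limit point is the Dirac mass at $\bar f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LD}]
Suppose that the left-hand side equals $-c>-\infty$. Along a subsequence that realises it, the measures $\PP^N=\Peq(\,\cdot\,|\mu^N\in\mathcal C)$ satisfy the hypothesis of Theorem~\ref{thm:var}. Since $\mathcal C$ is closed, the limit curves lie in $\mathcal C$. The claim follows from \eqref{eq:forward}.
\end{proof}

\begin{remark}\label{rem:data}
Suppose first that $f_0$ has bounded spatial density, and let $F^N$ be $f_0^{\otimes N}$ conditioned on the spheres being disjoint. Each added sphere lowers the normalising constant by a factor $1-O(\eps)$. So this constant is $e^{-o(N)}$, which gives $\mu_0^N\to f_0$ by Hoeffding's inequality. For the same reason, the first marginal of $F^N$ is at most $(1+O(\eps))f_0$. It therefore converges to $f_0$ in $L^1$, and dominated convergence gives $\frac1N\cH(F^N|G_N)\to\cH(f_0|\m)$.

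For general $f_0$ of finite energy and entropy, apply this to the normalised truncations $f_0\wedge\Gamma\m$ and let $\Gamma=\Gamma_N\to\infty$ sufficiently slowly.
\end{remark}

\appendix

\section{Weak--strong uniqueness}

The following is a variant of the weak--strong uniqueness principle of Lions \cite{Lio94}. We give a proof for the notion of solution in Definition~\ref{def:TCRE}.

\begin{lemma}\label{lem:unique}
Let $f,\bar f$ be DiPerna--Lions solutions on $[0,T]$ with the same datum $f_0$. Assume that $\cE(f_t)\leq\cE(f_0)$ for all $t$ and that $\bar f\leq Ce^{-|v|^2/C}$. Then $f=\bar f$.
\end{lemma}

\begin{proof}
Write $Q(a,b)=\int(a'b'_*-ab_*)B\dd v_*\dd\omega$ and $\jb v=(1+|v|^2)^{1/2}$. Put $u=(\bar f-f)_+$ and $y(t)=\int u_t$. Since $Q(\bar f,\bar f)-Q(f,f)=Q(\bar f-f,f)+Q(\bar f,\bar f-f)$, along a.e.\ characteristic we have
\[
\partial_tu^\#\leq Q(u,f)^\#+|Q(\bar f,\bar f-f)|^\#\;.
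\]
Because $u\leq\bar f$, the gain and loss parts of $Q(u,f)$ are integrable, and their integrals cancel. Hence
\[
y(t)\leq C\int_0^t\!\!\int\jb v\,|f_s-\bar f_s|\dd z\dd s\;.
\]
The Gaussian bound implies that $\bar f$ conserves energy. The masses of $f$ and $\bar f$ agree and $\cE(f_s)\leq\cE(\bar f_s)$. So for $R\geq1$,
\[
\int|f_s-\bar f_s|=2y(s)\;,\qquad\int\jb v^2|f_s-\bar f_s|\leq2\int\jb v^2u_s\leq2R^2y(s)+Ce^{-R^2/C}\;.
\]
Using $\jb v\leq R+\jb v^2/R$ and Gronwall's inequality, we get $y(t)\leq C\exp(CRT-R^2/C)$. Letting $R\to\infty$ gives $y=0$.
\end{proof}

\end{document}
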